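\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm,enumitem,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\Ha}{\mathcal H^1}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}

\title{Regularity of planar Griffith minimizers at a traction-free boundary and along Lipschitz arcs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

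\begin{abstract}
We study minimizers of the planar Griffith energy in isotropic elasticity, with no assumption on the number of components of the crack. We prove the analogue of the Mumford--Shah conjecture at every point of a $C^{1,\alpha}$ traction-free boundary: the crack is locally empty, or is a single arc meeting the boundary at a right angle. In the interior, we prove that a point is a regular point or a triple junction as soon as one blow-up of the crack at this point contains a Lipschitz graph. No smallness of the energy is required, and nothing is assumed on the rest of the crack. The proofs combine a Rellich inequality with a rigidity property of stress-free crack faces.
\end{abstract}

\tableofcontents

\section{Introduction}

Fix Lam\'e coefficients with $\mu>0$ and $\lambda+\mu>0$, and set $\A\xi=\lambda(\tr\xi)I+2\mu\xi$ and $W(\xi)=\A\xi:\xi$ for symmetric matrices $\xi$. A \emph{pair} in an open set $\Om\subset\R^2$ consists of a relatively closed set $K\subset\Om$, the crack, and a displacement $u\in H^1_\loc(\Om\setminus K,\R^2)$. Its Griffith energy is the measure
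\[
m_{u,K}(V)=\int_{V\cap\Om\setminus K}W(e(u))+\Ha(V\cap K),\qquad e(u)=\tfrac12(\nabla u+\nabla u^T).
\]
This is the static energy in the model of brittle fracture of Francfort and Marigo \cite{FM}. The basic regularity question is the analogue of the Mumford--Shah conjecture: is the crack of a minimizer locally a finite union of $C^1$ arcs?

For the scalar Mumford--Shah functional, Bonnet \cite{B} treated connected sets, and David and L\'eger \cite{DL} classified the global minimizers that disconnect the plane. The full conjecture was recently proved by Deangelis \cite{De1}; see also \cite{OAI}. Boundary regularity is studied in \cite{MaSo,D} for the Neumann condition and in \cite{De2} for the Dirichlet condition.

For the Griffith energy, $\eps$-regularity near flat cracks was obtained in \cite{BIL,LL2} under topological assumptions, and in \cite{FLS} without them. The singular set has dimension less than one \cite{FLS3}. Labourie, Lemenant and Nahon \cite{LLN} then classified the global minimizers with connected crack, and showed that a connected crack is made of regular points, isolated triple junctions and isolated tips. Thus, to describe the crack near a given point, one has so far needed to know either that it is connected or that all of it is already flat. We are not aware of any description of the crack at a traction-free boundary.

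The main obstacle is the possible accumulation of small components. The monotonicity formula of \cite{LLN} requires the Airy function to vanish on the whole crack, which need not hold when there are several components. The argument of \cite{De1} translates one piece of the crack relative to the rest, but in elasticity the interaction energy is biharmonic in the translation, and obeys no maximum principle. Finally, the traction-free condition cannot be removed by an even reflection. In this paper we rule out the accumulation of components at the boundary, and near any Lipschitz arc of the crack.

\begin{definition}[Competitors]
Let $B$ be a disc, which may meet $\partial\Om$. A \emph{competitor} of $(u,K)$ in $B$ is a pair $(v,L)$ in $\Om$ that coincides with $(u,K)$ outside a compact subset of $B$. It is \emph{topological} if two points of $\Om\setminus(K\cup B)$ that lie in different components of $\Om\setminus K$ also lie in different components of $\Om\setminus L$.
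\end{definition}

\begin{definition}[Minimizers]
Assume that $m_{u,K}$ is locally finite in $\Om$, and that every disc centred on $K$ meets $K$ in positive length. The pair is a \emph{minimizer} if
\begin{equation}\label{min}
m_{u,K}(B)\le m_{v,L}(B)
\end{equation}
for all discs $B\Subset\Om$ and all competitors in $B$. It is a \emph{topological minimizer} if this holds for topological competitors, and a \emph{global minimizer} if in addition $\Om=\R^2$. A minimizer is a \emph{minimizer up to the boundary near $z_0\in\partial\Om$} if, for some disc $B$ centred at $z_0$, we have $m_{u,K}(B)<\infty$ and \eqref{min} holds for all competitors in $B$.
\end{definition}

For instance, when the displacement is prescribed on a closed part of $\partial\Om$, a solution of the Griffith problem is a minimizer up to the boundary near every other boundary point.

A \emph{blow-up} at $z_0$ is a limit of the pairs $\bigl(r^{-1/2}u(z_0+r\,\cdot),(K-z_0)/r\bigr)$ along a sequence $r\to0$. A \emph{blow-down} is such a limit with $z_0=0$ and $r\to\infty$. A \emph{Lipschitz graph} is the graph of a Lipschitz function $\R\to\R$ in some orthonormal frame. A \emph{triple junction} is a union of three rays making angles of $2\pi/3$.

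\subsection{Main results}

Below, $\kappa\in(0,\frac14]$ is a fixed exponent. Our first result settles the regularity question at a traction-free boundary.

\begin{theorem}\label{T1}
Let $\partial\Om$ be of class $C^{1,\alpha}$ near $z_0\in\partial\Om$, and let $(u,K)$ be a minimizer up to the boundary near $z_0$. Then, in a neighbourhood of $z_0$, the crack is either empty or a single arc ending at $z_0$. This arc is $C^{1,\kappa}$ up to $z_0$, where it is orthogonal to $\partial\Om$.
\end{theorem}

In particular, each compact part of such a boundary has a neighbourhood in which the crack is a finite union of disjoint $C^{1,\kappa}$ arcs. The second result characterizes regular points and triple junctions in the interior.

\begin{theorem}\label{T2}
Let $(u,K)$ be a minimizer in $\Om$ and let $z_0\in K$. Assume that the crack of one blow-up at $z_0$ contains a Lipschitz graph. Then, in a neighbourhood of $z_0$, the set $K$ is either a $C^{1,\kappa}$ curve, or the union of three arcs that are $C^{1,\kappa}$ up to $z_0$ and meet there at angles of $2\pi/3$.
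\end{theorem}

The converse is obvious. The Lipschitz constant is arbitrary, and the graph need only be a subset of the limit crack. Since the union of two distinct rays from a point is a Lipschitz graph, we obtain the following.

\begin{corollary}
The conclusion of Theorem~\ref{T2} holds at every non-terminal point of a piece of Lipschitz graph contained in $K$. It also holds at every point where two arcs of $K$ arrive with distinct half-tangents.
\end{corollary}

Theorem~\ref{T2} rests on a statement about global minimizers in the spirit of \cite{DL}. Its growth assumption holds for all blow-ups (Lemma~\ref{L:grad}).

\begin{theorem}\label{T3}
Let $(u,K)$ be a global minimizer such that $\int_{B_R\setminus K}|\nabla u|^2\le C_0R$ for some $C_0$ and all $R\geq 1$. If $K$ contains a Lipschitz graph, then some blow-down has zero strain, and its crack is a line through the origin or a triple junction centred at the origin.
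\end{theorem}

We do not prove the full interior conjecture. Theorem~\ref{T2} says nothing about points where no blow-up contains a Lipschitz graph. These include the tips, and conceivably spirals or accumulation points of small components.

The proofs have two ingredients. The first is to translate the whole configuration towards a Lipschitz boundary, and to discard what leaves the domain. The other components of the crack move rigidly, so their number and shape play no role. This gives a Rellich inequality, which bounds the integral of $|e(u)|^2$ along the boundary over all scales at once. Hence the stress vanishes on the boundary of the limit configurations. Rellich identities for the Lam\'e system are classical \cite{DKV}, and the flux involved is Rice's $J$-integral \cite{Ri}.

A stress-free face does not force the solution to be trivial. It provides only three of the four Cauchy data of the Airy function $\phi$, and the opening cracktip has stress-free faces. The second ingredient deals with this degeneracy. If the face lies on $\{y=0\}$, then
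\[
y\,\Delta\phi=2\,\partial_y\phi
\]
in the entire adjacent component of the complement of the crack. This is the relation satisfied by Westergaard's stress functions \cite{W}. Since it is of second order and $\phi\in H^2$, it holds \emph{across} all the cracks surrounded by that component, however irregular they are. They then disappear from the problem.

\subsection{Organization of the paper}

Section~\ref{S2} collects known results and extends the compactness theory to the boundary. Section~\ref{S3} contains the Rellich inequality and its consequences. In Section~\ref{S4} we study rigid components and stress-free faces. Section~\ref{S5} turns information on blow-ups into regularity, and Section~\ref{S6} contains the proofs of the three theorems.

\section{Preliminaries}\label{S2}

\subsection{Notation and known results}

We write $z=(x,y)$, $H=\{y>0\}$, $\sigma=\A e(u)$ and $m=m_{u,K}$. The disc of centre $z$ and radius $r$ is $B_{z,r}$, and $B_r=B_{0,r}$. A \emph{rigid motion} is an affine map with skew-symmetric gradient. A \emph{component} always means a component of $\Om\setminus K$. It is \emph{rigid} if $e(u)=0$ in it. Since $u$ is analytic off $K$, it suffices for this that $e(u)$ vanish on an open subset.

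Cutting out a disc gives $m(B_{z,r})\le2\pi r$ wherever the pair is minimizing. As $\nabla^2u$ is a linear combination of derivatives of $e(u)$, interior estimates give
\begin{equation}\label{hess}
|\nabla^2u(z)|\le C\dist(z,K\cup\partial\Om)^{-3/2}.
\end{equation}
We use the following results from the literature.

\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} \emph{Density} \cite{FLS2,L}. The crack of a topological minimizer is rectifiable, and $\Ha(K\cap B_{z,r})\ge r/C_A$ whenever $z\in K$ and $B_{z,r}\subset\Om$.

\item\label{R2} \emph{Compactness} \cite[Theorem 2.7, Lemma 3.3]{LL}. Let $(u_k,K_k)$ be topological minimizers in open sets that eventually contain each compact subset of $\Om$. A subsequence converges to a topological minimizer $(u,K)$ in $\Om$, in the following sense: $K_k\to K$ locally in the Hausdorff distance; on each component $O$, $u_k-a_k^O\to u$ locally for some rigid motions $a_k^O$; and $m_{u_k,K_k}\to m_{u,K}$ weakly in $\Om$. The crack of a global minimizer with zero strain is empty, a line or a triple junction \cite{LL,D}.

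\item\label{R3} \emph{$\eps$-regularity} \cite[Section 2.2]{FLS}. There are $\eps_0,\gamma_0>0$ with the following property. Let $(u,K)$ be a minimizer in $B_1$ with $0\in K$. Suppose that $K$ lies within $\eps_0$ of a line through $0$, and that the mean rigid motions of $u$ on the two sides differ by at least $1/\eps_0$ at every point of $K$. Then $K\cap B_{\gamma_0}$ is a $C^{1,1/4}$ graph. The proof also bounds its $C^{1,1/4}$ norm in terms of $\A$.

\item\label{R4} \emph{Access to the crack} \cite[Section 1]{LLL}. Let $(u,K)$ be a minimizer. If $z\notin K$ and $B_{z,\ell}\subset\Om$, there is a $1$-Lipschitz path $\gamma:[0,\ell]\to\Om\setminus K$ starting at $z$ with $\dist(\gamma(t),K)\ge ct$. For $z_0\in K$ and small $r$, the set $B_{z_0,r}\setminus K$ is covered by a bounded number of John domains contained in $B_{z_0,3r}\setminus K$, with uniform constants and centres on $\partial B_{z_0,2r}$. Finally, $\nabla u\in L^2(V\setminus K)$ for $V\Subset\Om$.

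\item\label{R5} \emph{Decay in sectors} \cite{KKLO}, \cite[Section 3.2]{LLN}. Let $P\subset B_1$ be bounded by two Lipschitz arcs from $0$ to $\partial B_1$, whose tangents make an angle at most $\pi/4$ with the radius. Assume that each $P\cap\partial B_r$ is an arc of angle at most $3\pi/2$. If $w$ is a finite-energy solution of the Lam\'e system in $P$, traction-free on the two arcs, then
\[
\int_{P\cap B_r}|e(w)|^2\le Cr^{1+\kappa}\int_P|e(w)|^2 .
\]
This is the cited estimate applied to the Airy function of $w$, which vanishes outside $P$. We take $\kappa\le\frac14$.
\end{enumerate}

By a diagonal argument, an iterated blow-down is a blow-down, and a blow-up or blow-down of a blow-up at $z_0$ is a blow-up at $z_0$.

\subsection{A bound on the full gradient}

\begin{lemma}\label{L:grad}
Let $(u,K)$ be a minimizer and $z_0\in K$. There is $C_0$ such that $\int_{B_{z_0,r}\setminus K}|\nabla u|^2\le C_0r$ for small $r$. After adding a rigid motion on each component, every blow-up $(v,L)$ at $z_0$ satisfies $\int_{B_R\setminus L}|\nabla v|^2\le C_0R$ for all $R$.
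\end{lemma}

\begin{proof}
Let $z\notin K$ be close to $z_0$, let $d=\dist(z,K)$, and let $\gamma$ be the path of \ref{R4}, with $\ell$ small and fixed. Then $\dist(\gamma(t),K)\ge c(d+t)$, and $\gamma(\ell)$ lies in a fixed compact subset of $\Om\setminus K$. Integrating \eqref{hess} along $\gamma$ gives $|\nabla u(z)|\le Cd^{-1/2}$.

On each John domain $U$ of \ref{R4} that meets $B_{z_0,r}$, Korn's inequality gives a matrix $A$ with $\int_U|\nabla u-A|^2\le Cr$. The domain contains a disc of radius $cr$ on which $|\nabla u|\le Cr^{-1/2}$, so $|A|\le Cr^{-1/2}$. This proves the first claim. Along a blow-up sequence the matrices $\nabla a_k^O$ are then bounded, so the $a_k^O$ can be replaced by constants. The second claim follows by lower semicontinuity.
\end{proof}

\subsection{Blow-ups at the boundary}

In the setting of Theorem~\ref{T1}, we take $z_0=0$ with inner normal $(0,1)$. The rescaled domains then converge to $H$. The next proof follows Bonnet's scheme \cite{B}.

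\begin{proposition}\label{P:limit}
Every sequence of rescalings $(u_k,K_k)$ at $z_0$, with radii tending to $0$, has a subsequence converging in $H$ to a pair $(u,K)$. The energies $m_k$ converge weakly to $m$ in all of $\R^2$. Moreover, \eqref{min} holds for every disc $B\subset\R^2$ and every topological competitor in $B$.
\end{proposition}

\begin{proof}
The convergence in $H$ is given by \ref{R2}. Let $(v,L)$ be a topological competitor in $B$. Enlarging $B$, we may assume that $\partial B$ crosses $\partial H$ and meets $K$ in a finite set. After vertical translations tending to zero, the rescaled domains satisfy $\Om_k\cap2B\subset H$.

Let $Z$ be a finite union of discs, of total perimeter at most $\delta$, that covers $\partial B\cap(K\cup\partial H)$. Take a thin collar of $\partial B$. On its part in $H\setminus Z$ we have $v=u$, the sets $K$, $L$ and $K_k$ are absent for large $k$, and $u_k-a_k^O\to u$ in $C^1$. Let $\chi$ be a cut-off function supported in the collar and equal to $1$ near $\partial B$.

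Since $(v,L)$ is topological, each connected piece $P$ of $(B\cap H)\setminus(L\cup\overline Z)$ meets the collar in at most one component $O$ of $H\setminus K$. Set
\[
v_k=v+a_k^O+\chi\,(u_k-a_k^O-u)\quad\text{in }P,
\]
or $v_k=v$ if $P$ misses the collar. Set $v_k=0$ in $Z$ and $v_k=u_k$ outside $B\cup Z$. The new crack is $\partial Z$, together with $L$ in $B\setminus Z$ and $K_k$ outside $B\cup Z$. Its restriction to $\Om_k$ is a competitor, so $\limsup m_k(B)\le m_{v,L}(B)+\delta$.

Since $m(B)\le\liminf m_k(B)$, this proves \eqref{min}. The choice $(v,L)=(u,K)$ shows that no mass concentrates on $\partial H$.
\end{proof}

We call \emph{limit pair} either a global minimizer, with $\Om=\R^2$, or a blow-up at a boundary point, with $\Om=H$.

\subsection{Components of limit pairs}

The next two lemmas are variants of arguments from \cite{LL} and \cite[Proposition 3.1]{LLL}.

\begin{lemma}\label{L:open}
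There are $\delta,\tau>0$ with the following property. Let $(u,K)$ be a minimizer or a limit pair, with $B_1\Subset\Om$, $0\in K$ and $K\cap B_1\subset\{|y|\le\delta\}$. Let $a^\pm$ be the rigid motions closest to $u$ in $L^2(D^\pm)$, where $D^\pm=B_1\cap\{\pm y>\delta\}$. For a limit pair, assume that $D^+$ and $D^-$ lie in the same component, or that one of them lies in a bounded component. Then
\[
\|e(u)\|_{L^2(B_1)}+\|a^+-a^-\|_{L^2(B_1)}\ge\tau .
\]
\end{lemma}

\begin{proof}
Let $Z$ be the union of the two discs of radius $4\delta$ centred at $(\pm\frac12,0)$. Let $\chi$ be a cut-off function between $B_{1/2}$ and $B_{1/2+\delta}$. Take $v=\chi a^++(1-\chi)u$ outside $Z$, $v=0$ in $Z$, and
\[
L=\bigl(K\setminus(B_{1/2+\delta}\cup Z)\bigr)\cup\partial Z .
\]
The only new connection is between $D^+$ and $D^-$, so for a limit pair this competitor is topological in a large disc. We have removed a length at least $1/(2C_A)$ and added $16\pi\delta$. By Korn's inequality, the elastic energy increases by at most $C\delta^{-2}(\|e(u)\|^2+\|a^+-a^-\|^2)$. Choose $\delta$, then $\tau$.
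\end{proof}

\begin{lemma}\label{L:comp}
A limit pair has finitely many components, and they are all unbounded.
\end{lemma}

\begin{proof}
A bounded component $O$ is rigid by minimality, and its rigid motion can be changed at no cost. At $\Ha$-almost every point $z$ of its reduced boundary in $\Om$, the set $K$ has a tangent by \ref{R1}, and $r^{-1}\int_{B_{z,r}}|e(u)|^2\to0$. At a small scale around such a point, $O$ contains one of the sets $D^\pm$, and we may arrange that $a^+=a^-$. This contradicts Lemma~\ref{L:open}.

Each component therefore meets all large circles centred at $0$. Since $\Ha(K\cap B_{2R})\le4\pi R$, there are arbitrarily large such circles that meet $K$ in at most $4\pi$ points. This bounds the number of components.
\end{proof}

\section{A Rellich inequality for cracked domains}\label{S3}

\subsection{The inequality}

Let $D=\{y>g(x)\}$ with $g$ Lipschitz. We consider two situations.
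\begin{enumerate}[label=(\alph*)]
\item $(u,K)$ is a global minimizer and $\partial D\subset K$.
\item $D$ coincides with $\Om$ in a disc where $(u,K)$ is a minimizer up to the boundary. Test functions are then supported in this disc.
\end{enumerate}
For a smooth compactly supported field $X$ such that $\nabla u\in L^2(D\cap\spt\nabla X)$, we set
\[
F_D(X)=\int_{D\setminus K}\Bigl(2\sigma:(\nabla u\,\nabla X)-W(e(u))\dive X\Bigr)-\int_{K\cap D}\dive_KX\,d\Ha .
\]

\begin{proposition}\label{P:rellich}
Let $e$ be a unit vector such that $D+se\subset D$ for all $s>0$. Let $\eta\ge0$ be smooth with compact support, let $S=D\cap\spt\nabla\eta$, and assume that $\nabla u\in L^2(S)$. For $0<t\le c/\|\nabla\eta\|_\infty$, the layer $\Lambda_t=\{z\in D:z-t\eta(z)e\notin D\}$ satisfies
\begin{equation}\label{rellich}
m(\Lambda_t)\le2t\,F_D(\eta e)+Ct^2\|\nabla\eta\|_\infty^2\Bigl(\int_{S\setminus K}|\nabla u|^2+\Ha(K\cap S)\Bigr).
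\end{equation}
In particular $F_D(\eta e)\ge0$.
\end{proposition}

\begin{proof}
The diffeomorphism $\Theta=\mathrm{id}-t\eta e$ satisfies $\Theta^{-1}(D)=D\setminus\Lambda_t$. Inside $D$, replace the pair by $(u\circ\Theta^{-1},\Theta(K))$, and leave everything else unchanged. This competitor is topological, because $\Theta^{-1}$ maps a path in $D\setminus\Theta(K)$ to a path in $D\setminus K$. Its energy in $D$, localized to a disc containing $\spt\eta$, is
\[
\int_{D\setminus(\Lambda_t\cup K)}W\bigl(\mathrm{sym}(\nabla u\,(\nabla\Theta)^{-1})\bigr)\det\nabla\Theta+\int_{K\cap D\setminus\Lambda_t}|\nabla\Theta\,\tau_K|\,d\Ha,
\]
where $\tau_K$ is the unit tangent to $K$.

Expand the integrands in $t$. At order zero we get the original energy minus $m(\Lambda_t)$. The remainder of order two is bounded by the last term of \eqref{rellich}. The term of order one is $tF_D(\eta e)$, minus the contribution of $\Lambda_t$. That contribution is at most
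\[
Ct\|\nabla\eta\|_\infty\bigl(m(\Lambda_t)^{1/2}\|\nabla u\|_{L^2(S)}+m(\Lambda_t)\bigr)
\le\tfrac12m(\Lambda_t)+Ct^2\|\nabla\eta\|_\infty^2\|\nabla u\|_{L^2(S)}^2 .
\]
Minimality now gives \eqref{rellich}. Dividing by $t$ and letting $t\to0$ gives the last assertion.
\end{proof}

\subsection{Consequences along a Lipschitz graph}

Let $\ell\subset K$ be a ray from the origin. We say that a side of $\ell$ is \emph{stress-free} if $K$ misses an open sector adjacent to $\ell$ on that side, and the trace of $e(u)$ on $\ell$ from that side vanishes. This trace makes sense, since $u$ is then smooth up to $\ell\setminus\{0\}$.

\begin{lemma}\label{L:layer}
Let $(u,K)$ be a limit pair, $\ell\subset K$ a ray from the origin, and fix a side of $\ell$. Let $N_{r,t}$ be the set of points of $B_{2r}\setminus\overline{B_{r/2}}$ on that side whose distance to $\ell$ lies in $(0,t)$. If $m(N_{r,t})\le Ct^2/r$ for all $r>0$ and $t<cr$, then that side is stress-free.
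\end{lemma}

\begin{proof}
Suppose that $z\in K$ lies on that side, with $|z|=r$, at a small distance $d>0$ from $\ell$. By \ref{R1}, $d/(2C_A)\le m(N_{r,2d})\le4Cd^2/r$. Hence $d/r$ is bounded below, which gives the sector. Then $t^{-1}\int_{N_{r,t}}W(e(u))\to0$ as $t\to0$, so the trace vanishes.
\end{proof}

\begin{proposition}\label{P:graph}
Under the assumptions of Theorem~\ref{T3}, let $\Gamma\subset K$ be the graph. In every blow-down, $\Gamma$ becomes a union of two distinct rays from the origin, and both sides of both rays are stress-free.
\end{proposition}

\begin{proof}
Write $\Gamma=\{y=g(x)\}$, and let $D_\pm$ be its two sides. For $e$ in an open cone of directions, the distribution $\eta\mapsto F_{D_\pm}(\eta e)$ is nonnegative by Proposition~\ref{P:rellich}. It is therefore a Radon measure. If $\eta_R$ is a standard cut-off function between $B_R$ and $B_{2R}$, then
\[
F_{D_\pm}(\eta_Re)\le\frac CR\Bigl(\int_{B_{2R}\setminus K}|\nabla u|^2+\Ha(K\cap B_{2R})\Bigr)\le C .
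\]
Using two independent directions, we see that $F_{D_+}$ and $F_{D_-}$ are \emph{finite} vector measures on $\R^2$.

Deforming the whole pair by $\mathrm{id}-tX$, with $t$ of either sign, gives
\[
\int_\Gamma\dive_\Gamma X\,d\Ha=F_{D_+}(X)+F_{D_-}(X).
\]
Thus the unit tangent of $\Gamma$ has finite total variation. So $g'$ has limits at $\pm\infty$, and $\Gamma/R$ converges to a union of two rays.

Fix $\eta\ge0$ supported in $B_4\setminus\overline{B_{1/4}}$ and equal to $1$ on $B_2\setminus B_{1/2}$, and let $e=(0,\pm1)$. Apply \eqref{rellich} to the pair rescaled by $R$. The first term on the right is $2tF_{D_\pm}(\eta(\cdot/R)e)$, which tends to $0$ as $R\to\infty$ because the measure is finite. The second is at most $Ct^2$, uniformly in $R$. Hence every blow-down satisfies the hypothesis of Lemma~\ref{L:layer} with $r=1$, on each side of each ray. The set of blow-downs is invariant under rescaling, so the hypothesis holds for all $r$.
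\end{proof}

\subsection{Consequences at the boundary}

We work in the setting of Theorem~\ref{T1}. Near $z_0$ we have $\Om=\{y>g(x)\}$, where $g$ is $C^{1,\alpha}$ and $1$-Lipschitz. A boundary point is called \emph{free} if it is not in $\overline K$. Near a free point, $u$ is $C^1$ up to the boundary by Schauder estimates.

We first need a density bound at the boundary. It follows from a quantitative version of the same translation argument.

\begin{lemma}\label{L:elim}
There are $\eps,c>0$ such that, for $p\in\partial\Om$ near $z_0$ and small $r$, the condition $m(B_{p,r})\le\eps r$ implies $K\cap B_{p,cr}=\emptyset$.
\end{lemma}

\begin{proof}
Let $\rho=y-g(x)$. After rescaling, we may assume that $p=0$ and $m(\{|x|<4,\ 0<\rho<4\})\le\eps$. We show that $K$ misses $\{|x|<\frac12,\ \rho<\frac18\}$.

\emph{Step 1: a good contour.} Let $\mathcal C_a=\{|x-a|<\rho<2\}$. By Fubini's theorem, there are $a\in(-2,-1)$ and $b\in(1,2)$ such that
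\[
\int_{\mathcal C_a\cup\mathcal C_b}\rho^{-1}\,dm\le C\eps .
\]
For $0<s\le\frac32$, let $I_s$ be the set where $\rho=s$ and $\dist(x,\{a,b\})\le s/4$. If $\eps$ is small, \ref{R1} shows that $K$ stays at distance at least $cs$ from $I_s$, and away from $G=\{|x|<3,\ \frac12<\rho<2\}$. By interior estimates, $|e(u)|+|\nabla e(u)|\le C\sqrt\eps$ on $G$, and the function $N(s)=\sup_{I_s}(|e(u)|+s|\nabla e(u)|)$ satisfies $\int_0^{3/2}N^2\le C\eps$.

Subtract a rigid motion so that $|\nabla u|\le C\sqrt\eps$ on $G$. Then $M(s)=\sup_{I_s}|\nabla u|$ is at most $C\sqrt\eps+CN(s)+C\int_s^{3/2}N(s')\,ds'/s'$. Hardy's inequality gives
\begin{equation}\label{hardy}
\int_0^{3/2}M(s)^2\,ds\le C\eps .
\end{equation}

\emph{Step 2: the competitor.} Fix $t<\frac14$ and a small $\delta>0$, and let $e=(0,1)$. Set $P=\{a<x<b,\ 0<\rho<1\}$. Let $Z\subset P$ be the set where $\dist(x,\{a,b\})<\frac14\min(t,\rho)$ or $\rho>1-t$. Choose $0\le\eta\le1$, locally Lipschitz in $\Om$, with $\eta=0$ outside $P$, $\eta=1$ on $P\setminus Z$, and $|\nabla\eta|\le C/\min(t,\rho)$. Define
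\[
v=(1-\eta)\,u+\eta\,u(\cdot+te).
\]
The new crack is $K$ outside $P$ and $K-te$ inside $P$. Neither set meets $\overline Z\cap\Om$. Finally, cut out the discs of radius $\delta t$ centred at $(a,g(a))$ and $(b,g(b))$, and set $v=0$ in them. This costs a length at most $4\pi\delta t$.

On what remains of the two lateral parts of $Z$, we have $\rho\ge c\delta t$ and
\[
|u(z+te)-u(z)|^2\le t\int_\rho^{\rho+t}M^2 .
\]
These parts have width at most $\min(t,\rho)$, so by \eqref{hardy} they carry an energy at most $C\eps t/\delta$. The top part of $Z$ carries at most $C\eps t$. The energy on $P\setminus Z$ is at most
\[
m(P+te)\le m(P)-m(P\cap\{\rho\le t\})+C\eps t .
\]
Minimality, with $\delta=\sqrt\eps$, gives $m(P\cap\{\rho\le t\})\le C\sqrt\eps\,t$ for all $t<\frac14$.

A point of $K$ with $|x|<\frac12$ and $\rho=t/2$ would make the left side at least $ct$, by \ref{R1}. This is impossible for small $\eps$.
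\end{proof}

\begin{proposition}\label{P:free}
Let $(v,L)$ be a blow-up at $z_0$. Then $\Ha$-almost every point of $\partial H$ is free for $L$, and $e(v)=0$ at every free point. Moreover, suppose that a sequence of rescalings or of blow-ups at $z_0$ converges to $(v,L)$. Then each free point for $L$ has a neighbourhood that the approximating cracks eventually miss.
\end{proposition}

\begin{proof}
By Proposition~\ref{P:limit}, Lemma~\ref{L:elim} also holds for blow-ups, with smaller constants. The energy gives no mass to the boundary, so its density vanishes at $\Ha$-almost every boundary point. Almost every boundary point is therefore free, both for $K$ and for $L$. At a free point $p$ for $L$ we have $m_{v,L}(B_{p,r})=O(r^2)$. The last assertion follows from the convergence of the energies and Lemma~\ref{L:elim}.

Now choose a free point for $K$ on each side of $z_0$. Take $\eta\ge0$ equal to $1$ near $z_0$, such that $\spt\nabla\eta$ meets $\partial\Om$ only in crack-free neighbourhoods of these two points. By \ref{R4}, $\nabla u\in L^2(\Om\cap\spt\nabla\eta)$. Proposition~\ref{P:rellich} gives $m(\Lambda_t)\le Ct$. Letting $t\to0$, we obtain
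\[
\int_{B_{z_0,r}\cap\partial\Om\setminus\overline K}|e(u)|^2\,d\Ha<\infty\qquad\text{for small }r .
\]
This integral is invariant under rescaling, and it tends to $0$ with $r$. Near a free point for $L$, the rescaled strains converge uniformly up to the boundary, by Schauder estimates. Hence $e(v)=0$ there.
\end{proof}

\section{Study of rigid components and stress-free faces}\label{S4}

In this section $(u,K)$ is a limit pair in $\Om\in\{\R^2,H\}$.

\subsection{Rigid components}

A rigid component can be enlarged at no elastic cost. Precisely, let $O$ be rigid and let $T$ be a bounded open polygon. Then
\begin{equation}\label{enlarge}
m(\overline T)\le\Ha(\Om\cap\partial T\setminus O).
\end{equation}
To see this, extend the rigid motion of $O$ to $T$, and take $L=(K\setminus\overline T)\cup(\Om\cap\partial T\setminus O)$. A path that avoids $L$ can only enter and leave $\overline T$ through $O$. So this competitor is topological.

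\begin{lemma}\label{L:rigid}
Let $O$ be a rigid component.
\begin{enumerate}[label=(\roman*)]
\item $O$ is convex.
\item Let $\ell\subset K$ be a ray from the origin, and assume that $O$ contains an open sector adjacent to $\ell$. Then the other side of $\ell$ is stress-free.
\item In the setting of (ii), let $\Sigma\subset\Om$ be an open sector on the other side, bounded by $\ell$ and by a ray $\ell'\subset K\cup\partial\Om$. Then its angle $\theta$ is at least $\pi/2$. If $\theta=\pi/2$, then $m(\Sigma)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $T$ be a triangle with two closed sides in $O$, and let $I$ be the third side. By \eqref{enlarge}, $m(\overline T)\le\Ha(I\setminus O)$. From each point of $I\setminus O$, the segment orthogonal to $I$ that crosses $T$ ends in $O$, so it meets $K$. The orthogonal projection of $K\cap\overline T$ on the line of $I$ therefore has length at least $\Ha(K\cap\overline T)$. Hence the tangent to $K\cap\overline T$ is almost everywhere parallel to $I$.

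By the coarea formula, almost every chord of $T$ parallel to $I$ misses $K$, and so lies in $O$. Applying \eqref{enlarge} to the smaller triangles cut off by these chords gives $m(T)=0$. Thus $T\subset O$. The same holds for a slightly larger triangle, so $I\subset O$. Induction along polygonal paths shows that $O$ is convex.

(ii) Let $J\subset\ell$ be the segment where $r/8\le|z|\le4r$. On the side opposite to $O$, build a trapezoid $T_0$ with base $J$ and height $t<cr$, whose top side lies over $\{r/4\le|z|\le3r\}$. Let $T$ be the union of $T_0$ and its mirror image across $J$. Then \eqref{enlarge} gives $|J|+m(T_0)\le|J|+Ct^2/r$. We conclude by Lemma~\ref{L:layer}.

(iii) Assume that $\theta\le\pi/2$. Take $p\in\ell$ and $q\in\ell'$, with $|p|=R$ and $|q|=t$, and take $p'$ in the sector contained in $O$. Apply \eqref{enlarge} to the quadrilateral with vertices $0,q,p,p'$. The segment $[0,q]$ contributes the same amount to both sides. Hence the open triangle $T_R$ with vertices $0,q,p$ satisfies
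\[
m(T_R)\le|p-q|-R=-t\cos\theta+O(t^2/R).
\]
Letting $R\to\infty$, and then $t\to\infty$, proves the claim.
\end{proof}

\subsection{Stress-free faces}

\begin{lemma}\label{L:liouville}
Let $\psi\in H^2_\loc(\R^2)$ satisfy $y\Delta\psi=2\partial_y\psi$ almost everywhere, and $\int_{B_R}|\nabla^2\psi|^2\le CR$ for all $R$. If $\psi$ vanishes on a nonempty open subset of $\{y<0\}$, then $\psi\equiv0$.
\end{lemma}

\begin{proof}
The equation is elliptic with analytic coefficients in $\{y\ne0\}$, so $\psi=0$ on $\{y<0\}$. Taking the Laplacian of the equation gives $y\Delta^2\psi=0$ in $H$. Thus $\psi$ is biharmonic in $H$, with $\psi=\partial_y\psi=0$ on $\partial H$. The boundary estimate for this problem gives
\[
\sup_{B_R\cap H}|\nabla^2\psi|^2\le CR^{-2}\int_{B_{2R}}|\nabla^2\psi|^2\le C/R .
\]
Letting $R\to\infty$ shows that $\psi$ is affine, hence zero.
\end{proof}

\begin{proposition}\label{P:face}
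Let $O$ be a component containing an open half-disc, whose diameter $I$ lies in $K\cup\partial\Om$. Assume that $e(u)=0$ on $I$, from the side of the half-disc.
\begin{enumerate}[label=(\roman*)]
\item Suppose that $O$ misses an open sector $\Sigma$, with vertex $0$, which is adjacent to $I$ on the other side. Then $R^{1/2}(\sigma\mathbf 1_O)(R\,\cdot)\to0$ weakly in $L^2_\loc(\R^2)$ as $R\to\infty$.
\item If $\Om=H$ and every component contains such a half-disc with $I\subset\partial H$, then $e(u)\equiv0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) By isotropy, we may rotate so that $I\subset\{y=0\}$ and the half-disc lies above $I$. We may also assume that $\Sigma\subset\{y<0\}$.

For $X\in C_c^\infty(\R^2,\R^2)$, the field $X\mathbf 1_O$ is an admissible variation of $u$. Hence $\sigma\mathbf 1_O$ is divergence-free in all of $\R^2$. It therefore has an Airy function $\phi\in H^2_\loc(\R^2)$, whose Hessian is the cofactor matrix of $\sigma\mathbf 1_O$. We normalize $\phi$ to vanish on $\Sigma$. In $O$, the function $\Delta\phi=\tr\sigma$ is harmonic. Set
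\[
q=2\partial_y\phi-y\Delta\phi .
\]
In $O$ we have $\Delta q=-y\Delta^2\phi=0$. On $I$ we have $\nabla\phi=0$ and $\nabla^2\phi=0$, so
\[
q=0\qquad\text{and}\qquad\partial_yq=\partial_{yy}\phi-\partial_{xx}\phi=0\qquad\text{on }I .
\]
By uniqueness in the Cauchy problem for the Laplacian, $q=0$ in the half-disc. By analyticity, $q=0$ in the whole of $O$.

On each other component, and on $\R^2\setminus\overline\Om$, the function $\phi$ is affine, so $q$ is constant. There are finitely many components by Lemma~\ref{L:comp}, and $K$ has zero area. Therefore $q\in L^\infty(\R^2)$.

The functions $\phi_R=R^{-3/2}\phi(R\,\cdot)$ vanish on $\Sigma$ and satisfy $\int_{B_r}|\nabla^2\phi_R|^2\le Cr$ for all $r$. Moreover,
\[
2\partial_y\phi_R-y\Delta\phi_R=R^{-1/2}q(R\,\cdot)\longrightarrow0 .
\]
By Lemma~\ref{L:liouville}, every weak limit of $\phi_R$ in $H^2_\loc$ is zero.

(ii) Let $\phi$ be the Airy function of $\sigma\mathbf 1_H$ that vanishes on $\{y<0\}$. The argument above gives $q=0$ in every component, hence almost everywhere in $\R^2$. Lemma~\ref{L:liouville} gives $\phi=0$.
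\end{proof}

\section{Regularity near lines and triple junctions}\label{S5}

\subsection{Flat points}

A bound on the full gradient allows us to remove the condition on the jump from \ref{R3}.

\begin{lemma}\label{L:flat}
For every $M$ there are $\eps,\gamma>0$ with the following property. Let $(u,K)$ be a minimizer near $\overline{B_1}$, with $0\in K$, $K\cap B_1\subset\{|y|\le\eps\}$ and $\int_{B_1}|e(u)|^2\le\eps$. Assume that $\int|\nabla u|^2\le M$ on the two discs of radius $\frac14$ centred at $(0,\pm\frac12)$. Then $K\cap B_\gamma$ is a $C^{1,1/4}$ graph, with norm bounded in terms of $M$ and $\A$.
\end{lemma}

\begin{proof}
Let $a^\pm$ be the rigid motions given by Korn's inequality on $B_1\cap\{\pm y>\eps\}$. Their gradients are bounded by some $M'=M'(M)$. At any fixed scale $s<1$, the rigid motions of Lemma~\ref{L:open} and of \ref{R3} differ from $a^\pm$ by $o(1)$ as $\eps\to0$. Lemma~\ref{L:open} at scale $s$ gives
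\[
|a^+(0)-a^-(0)|+2M's\ge c\sqrt s-o(1).
\]
Fixing $s$ small, we get $|a^+(0)-a^-(0)|\ge c(M)>0$ for small $\eps$. At a fixed smaller scale $s'$, the normalized jump is then at least $c(M)/(2\sqrt{s'})$, which we can make as large as we like. The flatness at that scale is at most $\eps/s'$. So \ref{R3} applies.
\end{proof}

We will use the following consequence. Suppose that, in $B_{z_0,r}$, the crack is close in the Hausdorff distance to a triple junction centred at $z_0$. Suppose also that the normalized elastic energy is small, and that the gradient bound of Lemma~\ref{L:grad} holds. Applying Lemma~\ref{L:flat} at scale $r/10$ along each ray, we find that
\begin{equation}\label{annulus}
\parbox{0.8\textwidth}{in $\{r/4\le|z-z_0|\le r/2\}$, the crack consists of exactly one arc near each ray, with a scale-invariant $C^{1,1/4}$ bound and a tangent close to the radial direction.}
\end{equation}

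\subsection{Triple junctions}

\begin{proposition}\label{P:triple}
Let $(u,K)$ be a minimizer and $z_0\in K$. If one blow-up at $z_0$ is a triple junction centred at the origin, with zero strain, then so are all blow-ups at $z_0$.
\end{proposition}

\begin{proof}
Fix a small $\eps>0$. Call a radius $r$ \emph{good} if $\int_{B_{z_0,r}}|e(u)|^2\le\eps r$ and there is a triple junction $Y$ centred at $z_0$ such that, in $B_{z_0,r}$, each of $K$ and $Y$ lies within $\eps r$ of the other. It suffices to show that all small radii are good.

Suppose not, and let $R_k\to0$ be the radii of the given blow-up. There are bad radii $r_k<R_k$ such that all radii in $[2r_k,R_k]$ are good. Necessarily $R_k/r_k\to\infty$. Let $(v,L)$ be a blow-up along a subsequence of $(r_k)$. By \eqref{annulus}, $L\setminus B_1$ consists of three almost radial arcs, which bound three sectors of opening close to $2\pi/3$. We claim that $e(v)=0$.

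\emph{Step 1: the elastic energy of $v$ is finite.} Let $\tilde L$ be obtained from $L\setminus B_1$ by adding three radii of $B_1$. Extend $v$ from outside $B_1$ to a field $\tilde v$ of locally finite energy on $\R^2\setminus\tilde L$. Let $w$ minimize the elastic energy on $B_R\setminus\tilde L$, with $w=\tilde v$ on $\partial B_R$. The pair $(w,\tilde L)$ defines a topological competitor of $(v,L)$. Hence
\[
\int_{B_R}W(e(\tilde v-w))=\int_{B_R}W(e(\tilde v))-\int_{B_R}W(e(w))\le C,
\]
with $C$ independent of $R$. Applying \ref{R5} to $w$ in each sector, we get $\int_{B_r}|e(\tilde v)|^2\le C+Cr^{1+\kappa}R^{-\kappa}$. Now let $R\to\infty$.

\emph{Step 2: the three sectors lie in distinct components.} For dyadic $R$, let $a_j^R$ be the rigid motion given by Korn's inequality on the part of the $j$-th sector in $B_{2R}\setminus B_R$. By Step 1,
\[
|\nabla a_j^{2R}-\nabla a_j^R|\le C/R,\qquad\sup_{B_R}|a_j^{2R}-a_j^R|\le C .
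\]
Normalizing $v$ as in Lemma~\ref{L:grad}, we have $\nabla a_j^R\to0$. Hence $|\nabla a_j^R|\le C/R$ and $\sup_{B_{2R}}|a_j^R|=O(\log R)=o(\sqrt R)$. If two sectors lay in the same component, this would contradict Lemma~\ref{L:open}, applied at scale $R/10$ on their common arc.

\emph{Step 3: conclusion.} By Lemma~\ref{L:comp}, the components $O_j$ of the three sectors are the only ones. Test the equilibrium equation with $\chi_R(v-a_j^R)\mathbf 1_{O_j}$, where $\chi_R$ is a cut-off function between $B_R$ and $B_{2R}$. By Korn's inequality,
\[
\int_{O_j\cap B_R}|e(v)|^2\le C\int_{B_{2R}\setminus B_R}|e(v)|^2\longrightarrow0 .
\]
This proves the claim.

By \ref{R2}, $L$ is a triple junction, and it contains $0$. If it is centred at $0$, then $r_k$ is good for large $k$, a contradiction. Otherwise some blow-up at $z_0$ is a line with zero strain. Then $K$ is a $C^1$ curve near $z_0$ by Lemmas~\ref{L:grad} and~\ref{L:flat}, which contradicts the hypothesis.
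\end{proof}

\subsection{Regularity up to the vertex}

\begin{lemma}\label{L:vertex}
Assume that all blow-ups at $z_0$ have zero strain, and that one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item $z_0\in K$, and all blow-ups are triple junctions centred at the origin.
\item $z_0$ is as in Theorem~\ref{T1}, and all blow-ups have crack $\{0\}\times(0,\infty)$.
\end{enumerate}
Then, near $z_0$, the crack consists of three arcs in case (a) and of one arc in case (b). These arcs are $C^{1,\kappa}$ up to $z_0$.
\end{lemma}

\begin{proof}
In case (a), \eqref{annulus} holds for all small $r$. The same is true in case (b), with a single ray. Indeed, by Proposition~\ref{P:free}, $K$ misses the part of the annulus close to $\partial\Om$. Also, any fixed closed sector that avoids the normal and the tangent line is crack-free near $z_0$. Integrating \eqref{hess} radially gives $|\nabla u|\le C|z-z_0|^{-1/2}$ there, so Lemma~\ref{L:flat} applies.

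Thus $K\setminus\{z_0\}$ consists near $z_0$ of three almost radial arcs, or of one. Applying \ref{R5} in each sector gives $\int_{B_{z_0,r}}|e(u)|^2\le Cr^{1+\kappa}$. By \eqref{annulus} and Schauder estimates, $|e(u)|^2\le C|z-z_0|^{\kappa-1}$ on both faces of the arcs.

By the first variation formula, the curvature of each arc is, up to sign, the jump of $W(e(u))$ across it. It is therefore $O(|z-z_0|^{\kappa-1})$, and the tangent is $\kappa$-H\"older continuous up to $z_0$.
\end{proof}

\section{Proof of the main results}\label{S6}

We will use the following observation. Let $O$ be a rigid component, hence a convex set. The sets $O/R$ converge to its recession cone as $R\to\infty$. If this cone has nonempty interior, that interior is a rigid component of every blow-down.

\begin{proof}[Proof of Theorem~\ref{T3}]
Take a first blow-down. By Proposition~\ref{P:graph}, its crack contains two rays $\ell_1,\ell_2$ from the origin, and their four sides are stress-free. The two rays divide the plane into two sectors $D_+$ and $D_-$, and every component lies in one of them. So Proposition~\ref{P:face}(i) applies to each component adjacent to a ray.

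In a second blow-down, four open sectors adjacent to the four sides are therefore crack-free and unstrained. They lie in rigid components. In a third blow-down, these components become open convex sectors with vertex $0$, bounded by rays of the crack. We work with this third blow-down.

Each of these sectors is bounded by $\ell_1$ or $\ell_2$, and has a rigid component on the other side of that ray. By Lemma~\ref{L:rigid}(iii), its angle is at least $\pi/2$.

In $D_+$ there are two possibilities. Either a single such sector fills $D_+$, or there are two of them, possibly separated by an open sector $\Sigma$. In the latter case, these two sectors and one contained in $D_-$ have total angle at least $3\pi/2$. So $\Sigma$ has angle at most $\pi/2$, and Lemma~\ref{L:rigid}(iii) gives $m(\Sigma)=0$. The same argument applies to $D_-$.

Hence the strain vanishes almost everywhere, and the crack is a nonempty cone with vertex $0$. By \ref{R2}, it is a line or a triple junction.
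\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
By Lemma~\ref{L:grad}, the given blow-up satisfies the assumptions of Theorem~\ref{T3}. Its blow-downs are blow-ups at $z_0$. So one blow-up at $z_0$ has zero strain, and its crack is a line or a triple junction centred at the origin. In the first case we apply Lemmas~\ref{L:grad} and~\ref{L:flat}. In the second we apply Proposition~\ref{P:triple} and Lemma~\ref{L:vertex}. The three tangents at $z_0$ then form a triple junction, since they are the blow-up of $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
We may assume that $z_0\in\overline K$. Let $(v,L)$ be any blow-up at $z_0$. We show that $e(v)=0$ and $L=\{0\}\times(0,\infty)$. The theorem then follows from Lemma~\ref{L:vertex}.

All the blow-downs below are themselves blow-ups at $z_0$, so Propositions~\ref{P:limit} and~\ref{P:free} apply to them. A component is called a \emph{boundary component} if it contains a half-disc centred at a free point of $\partial H$.

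\emph{Step 1: in a blow-down $(v',L')$ of $(v,L)$, all boundary components are rigid.} By Propositions~\ref{P:free} and~\ref{P:face}(i), with $\Sigma=\{y<0\}$, the rescaled stress of each boundary component of $(v,L)$ tends weakly to zero. There are finitely many such components. Let $p$ be a free point for $L'$. By Proposition~\ref{P:free}, a half-disc centred at $p$ is eventually crack-free, so it lies in the rescaling of one of these components. Hence $e(v')=0$ on this half-disc.

\emph{Step 2: in a blow-down $(v'',L'')$ of $(v',L')$, each half of $\partial H$ is adjacent to a rigid sector.} The boundary components of $(v',L')$ are convex by Lemma~\ref{L:rigid}(i). Their closures meet $\partial H$ in finitely many closed intervals. These intervals cover $\partial H$, because free points are dense. So the closure of one boundary component $O_1$ contains a half-line $(-\infty,a]\times\{0\}$.

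Let $p$ be a free point for $L''$ on the negative axis. By Proposition~\ref{P:free}, a half-disc centred at $p$ is eventually contained in the rescalings of $O_1$. The recession cone of $O_1$ therefore has nonempty interior $S_1$. This is a sector adjacent to the negative axis, and a rigid component of $(v'',L'')$. In the same way we find a rigid sector $S_2$ adjacent to the positive axis.

\emph{Step 3: $e(v'')=0$, and $L''$ is empty or equal to $\{0\}\times(0,\infty)$.} If $S_1=H$ there is nothing to prove. Otherwise $S_1$ is bounded by a ray $\ell\subset L''$. By Lemma~\ref{L:rigid}(ii), the other side of $\ell$ is stress-free. Apply Proposition~\ref{P:face}(i) to the component on that side, with $\Sigma=S_1$. In one more blow-down, $S_1$ is unchanged and has a rigid component on the other side of $\ell$. By Lemma~\ref{L:rigid}(iii), the angle of $S_1$ is at least $\pi/2$. The same holds for $S_2$, and the two sectors are disjoint. So they are the two quadrants of $H$.

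\emph{Step 4: return to $(v,L)$.} The pair $(v'',L'')$ is a blow-down of $(v,L)$, along some sequence $R_k\to\infty$. By Step 3 and the convergence of the energies,
\[
\Ha(L\cap B_{2R_k}\setminus B_{R_k})\le(1+o(1))R_k .
\]
So there is $\rho_k\in(R_k,2R_k)$ such that $\partial B_{\rho_k}$ meets $L$ in at most one point. By Proposition~\ref{P:free}, the points $(\pm\rho_k,0)$ are free for large $k$.

By Lemma~\ref{L:comp}, every component of $(v,L)$ meets $\partial B_{\rho_k}$ for large $k$. There are thus at most two components, and they are boundary components. Proposition~\ref{P:face}(ii) now gives $e(v)=0$.

The components are then convex, by Lemma~\ref{L:rigid}(i), and they fill $H$ up to a null set. So $L$ is either empty or a ray issuing from a point of $\partial H$. By Lemma~\ref{L:rigid}(iii), applied on both sides, such a ray is vertical.

Finally, since $z_0\in\overline K$, Lemma~\ref{L:elim} gives $m_{u,K}(B_{z_0,r})\ge\eps r$ for all small $r$. By Proposition~\ref{P:limit}, $m_{v,L}(\overline{B_r})\ge\eps r$ for all $r>0$. Therefore $L$ is the vertical ray issuing from the origin.
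\end{proof}

\end{document}
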